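# Trace functions over the primes without automorphic forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of the theorem of Fouvry, Kowalski and Michel on sums of trace functions over primes. An average over sublattices of $\mathbf Z^2$ replaces the spectral theory of automorphic forms, and Parseval's identity replaces the geometric study of the Fourier–Möbius group. The proof also improves their exponents $1/24$ and $1/48$ to $1/16$ and $1/24$.

## 1. Introduction

Let $p$ be a prime; the letter $q$ always runs over primes. A *sheaf* means a middle-extension $l$-adic sheaf on $\mathbf P^1_{\mathbf F_p}$, with $l\ne p$, that is pure of weight $0$ where it is lisse. Sheaves on $\mathbf A^1$ are extended across $\infty$ by direct image. We view a trace function as a complex function on $\mathbf P^1(\mathbf F_p)$, and also as a $p$-periodic function on $\mathbf Z$.

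The *conductor* of a sheaf is its rank plus the sum of $1+\mathrm{Swan}_x$ over its singularities $x$. A sheaf is *exceptional* if it is geometrically a sum of copies of one sheaf $\mathcal L_\chi\otimes\mathcal L_\psi$, where $\chi$ is a multiplicative and $\psi$ an additive character, either possibly trivial.

Let $V$ be smooth and supported in $[1/2,2]$, with $V^{(j)}\ll_j Q^j$ for some $Q\ge1$ and all $j\ge0$. Put
$$E=E(X)=(1+p/X)^{1/2}p^{-1/8}.$$

**Theorem 1.** *Let $K$ be the trace function of a geometrically isotypic, non-exceptional sheaf. For all $X\ge2$ and $\varepsilon>0$,*
$$\sum_q K(q)V(q/X)\ll p^\varepsilon X(QE)^{1/2}=Q^{1/2}X(1+p/X)^{1/4}p^{-1/16+\varepsilon},\tag{1}$$
$$\sum_{q\le X}K(q)\ll p^\varepsilon XE^{1/3}=X(1+p/X)^{1/6}p^{-1/24+\varepsilon}.\tag{2}$$
*The implied constants depend only on $\varepsilon$, on the constants in the bounds for $V^{(j)}$, and polynomially on the conductor.*

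The theorem of Fouvry, Kowalski and Michel [FKM14, Theorem 1.5] bounds these sums by $p^\varepsilon XQE^{1/3}$ and $p^\varepsilon XE^{1/6}$. Theorem 1 contains it, because both sums are trivially $O(X)$ and
$$\min(1,(QE)^{1/2})\le QE^{1/3},\qquad \min(1,E^{1/3})\le E^{1/6}.$$

### Previous work

To my knowledge, [FKM14] has the best bounds and the only proof in this generality; [FKMS19] gives an exposition. That proof has three parts.

1. Smooth sums of $K(mn)$ are bounded as twists of Eisenstein series. This uses the Kuznetsov formula and the amplified second moment of [FKM15], primes in short intervals, the hybrid large sieve, and an iteration near the spectral parameter $0$.
2. General bilinear sums are bounded using the Fourier–Möbius group. One proves that this group is algebraic, classifies the cases of positive dimension, and treats the finite case with Swan conductors.
3. Heath-Brown's identity of high order leads to an optimization problem.

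Other methods cover special cases. Aggarwal, Holowinsky, Lin and Sun [AHLS] treat the smooth sums for Dirichlet characters by a delta method and Voronoi summation. For the classical Kloosterman sum and $X\le p$, [BFKMM] proves bounds stronger than (1) and (2). The bilinear estimates of [FKMS25] avoid automorphic forms, but they need monodromy hypotheses and deeper geometry, and they do not give polynomial dependence on the conductor.

### What is new

The main novelty is an elementary proof of the estimate in part 1, with the same saving (Proposition 4). Poisson summation gives a sum of $\widehat K(h/m)$ over integer vectors $(h,m)$. We factor each vector as $\gamma v$, where $\gamma$ is a matrix of prime determinant, and apply Cauchy–Schwarz in $v$.

Both this argument and part 2 need only one fact about the symmetries of $\widehat K$. We obtain it from Parseval's identity (Lemma 2). A single explicit identity replaces part 3.

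Several ideas are borrowed. The group $G$ below and its correlation sums come from [FKM15]. The sublattice average is a Hecke relation, so it is an elementary form of amplification [DFI, By]. Lemma 3 follows the standard argument, as in [FKM14, BFKMM]. Identity (14) is a second-order Vaughan identity in the spirit of [HB]. The better exponents come from grouping all the short variables together, as [BFKMM] did for Kloosterman sums.

No result of [FKM14] is used. Beyond textbook analytic number theory, we quote only the two standard facts (D) and (F) below.

Implied constants have the dependence stated in Theorem 1. We may assume that $\varepsilon<1/100$. We may also assume that $p$ exceeds any such constant, since otherwise trivial bounds suffice. We write $e(t)=e^{2\pi it}$.

## 2. Complete sums

**(D) Deligne's theorem** ([De]; see [FKM13, §3] for this form). A trace function is bounded by the rank. Let $t_1,t_2$ be the trace functions of two geometrically irreducible sheaves. Then $\sum_x|t_1(x)|^2=p+O(\sqrt p)$. If the sheaves are geometrically isomorphic, then $t_1=\lambda t_2$ with $|\lambda|=1$. Otherwise $\sum_x t_1(x)\overline{t_2(x)}\ll\sqrt p$. The constants are polynomial in the conductors.

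**(F) The Fourier transform** ([Ka, Chapter 8]; for the conductor, [FKM15, Proposition 8.2]). Let $K$ be the trace function of a geometrically irreducible sheaf of conductor $c$ that is not geometrically isomorphic to any $\mathcal L_\psi$. Then
$$\widehat K(x)=p^{-1/2}\sum_{y\in\mathbf F_p}K(y)e(xy/p)$$
is the restriction to $\mathbf F_p$ of the trace function $F$ of a geometrically irreducible sheaf of conductor $O(c^2)$.

### Reduction to the irreducible case

Take the arithmetic Jordan–Hölder factors of our sheaf on its lisse locus. Each is geometrically isotypic and non-exceptional, and has no larger conductor.

Each factor is in fact geometrically irreducible. Its geometric endomorphisms form a matrix algebra, on which Frobenius acts as conjugation by some element $T$, by Skolem–Noether. As $T$ is fixed by Frobenius, it is scalar by Schur's lemma. So Frobenius fixes the whole algebra, which by Schur's lemma again consists of scalars.

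Outside $O(1)$ residue classes, $K$ is the sum of the trace functions of these factors. The excluded classes contribute $O(X/p+1)=O(XE)$ to (1) and (2). This is acceptable, since the theorem is trivial for $E\ge1$. **From now on the sheaf is geometrically irreducible.**

### Symmetries

Since the sheaf is not exceptional, (D) gives
$$\sum_{y\in\mathbf F_p^\times}K(y)\chi(y)e(hy/p)\ll\sqrt p\qquad\text{for all }\chi\text{ and }h.\tag{3}$$
Let $\mathrm{GL}_2(\mathbf F_p)$ act on $\mathbf P^1(\mathbf F_p)$ by Möbius transformations. With $F$ as in (F), put
$$G=\{g\in \mathrm{GL}_2(\mathbf F_p): F\circ g=\lambda F\text{ for some }\lambda\in\mathbf C^\times\}.$$
This is a group containing the scalars. Pullback by $g$ preserves geometric irreducibility and the conductor, so (D) gives
$$\sum_{x\in\mathbf P^1(\mathbf F_p)}F(gx)\overline{F(x)}\ll\sqrt p\qquad(g\notin G).\tag{4}$$
Let $B$ be the subgroup of elements of $G$ of the form $\left(\begin{smallmatrix}a&b\\0&1\end{smallmatrix}\right)$.

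**Lemma 2.** *We have $|B|\ll1$. Consequently, only $O(1)$ elements of $G$ have any given bottom row.*

*Proof.* For an element of $B$ we have $\widehat K(ax+b)=\lambda\widehat K(x)$. By Fourier inversion,
$$K(y)e(by/p)=\lambda K(ay)\qquad(y\in\mathbf F_p).$$
If $a=1$ and $b\neq0$, then $K$ is nonzero at no more than one point of $\mathbf F_p$, contradicting (D). So $B$ embeds in $\mathbf F_p^\times$ through $a$, and is cyclic.

Suppose $|B|>1$ and take a generator, so that $a$ has order $|B|$. Put $x_0=b/(1-a)$ and $K_0(y)=K(y)e(x_0y/p)$. Then $K_0(y)=\lambda K_0(ay)$. Hence $\sum_{y\ne0}K_0(y)\chi(y)$ vanishes unless $\chi(a)=\lambda$, which holds for at most $(p-1)/|B|$ characters. By (D), Parseval and (3),
$$p\ll\sum_{y\neq0}|K_0(y)|^2=\frac1{p-1}\sum_\chi\Big|\sum_{y\ne0}K_0(y)\chi(y)\Big|^2\ll\frac p{|B|}.$$
Finally, if $g,g'\in G$ have the same bottom row, then $g'g^{-1}\in B$. ∎

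## 3. Bilinear sums

We recall the Pólya–Vinogradov bound. Let $k$ be $p$-periodic, with $\sum_{y \bmod p}k(y)e(hy/p)\ll\sqrt p$ for all $h$. Let $W$ be supported in an interval of length $O(N)$ and have total variation $O(Q)$. Completion and partial summation give
$$\sum_nk(n)W(n)\ll Q\,(Np^{-1/2}+p^{1/2})\log p.\tag{5}$$

**Lemma 3.** *Let $1\le M\le X$, and let $\alpha,\beta$ be sequences supported on $(M,2M]$ and $[1,2X/M]$. Then*
$$\sum_{m,n}\alpha_m\beta_nK(mn)V\Big(\frac{mn}X\Big)\ll\|\alpha\|_2\|\beta\|_2(X\log p)^{1/2}\Big(\frac1M+\frac Q{\sqrt p}+\frac{QM\sqrt p}X\Big)^{1/2}.$$

*Proof.* The terms with $p\mid m$ contribute $O(\|\alpha\|_2\|\beta\|_2(X/p)^{1/2})$, so we discard them. By Cauchy–Schwarz in $n$, the square of the remaining sum has modulus at most $\|\alpha\|_2^2\|\beta\|_2^2\max_m\sum_{m'}|C(m,m')|$. Here $m,m'\in(M,2M]$ are prime to $p$, and
$$C(m,m')=\sum_nK(mn)\overline{K(m'n)}\,V(mn/X)\overline{V(m'n/X)}.$$
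Plancherel's formula gives
$$\sum_{y\in\mathbf F_p}K(my)\overline{K(m'y)}e(hy/p)=\sum_{x\in\mathbf F_p}\widehat K\Big(\frac{m'x+h}m\Big)\overline{\widehat K(x)}.$$
By (4) and Lemma 2, this is $O(\sqrt p)$ for all $h$, unless $m'/m$ lies in one of $O(1)$ classes modulo $p$. For given $m$, this excludes $O(1+M/p)$ values of $m'$, for which we use $C(m,m')\ll X/M$. For the others we use (5) with $N=X/M$. Thus
$$\sum_{m'}|C(m,m')|\ll X/M+X/p+Q(Xp^{-1/2}+Mp^{1/2})\log p.\qquad∎$$

## 4. Smooth sums

**Proposition 4.** *Let $M,N,Q\geq1$. Let $f$ be smooth and supported in $[M/2,2M]\times[N/2,2N]$, with $\partial_1^i\partial_2^jf\ll_{i,j}(Q/M)^i(Q/N)^j$. Then*
$$S:=\sum_{m,n}f(m,n)K(mn)\ll p^\varepsilon Q\,MN\,E(MN).$$

*Proof.* By symmetry, assume $M\le N$. The bound is trivial if $MN<p^{3/4}$ or $Q>p^{1/8}$. If $N>p^{5/8}$, it follows by applying (3) and (5) to the sum over $n$, the terms with $p\mid m$ being $O(MN/p)$. So assume
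$$M\le N\le p^{5/8},\qquad MN\ge p^{3/4},\qquad Q\le p^{1/8}.$$
Put
$$Z=Qp^\varepsilon,\qquad H=Zp/N,\qquad L=p^{1/4},\qquad R=HM/L.$$
Our assumptions give
$$L\le H\le p,\qquad R\le p^{9/10},\qquad LH/M\le p.\tag{6}$$

**Step 1: Poisson summation.** For a column vector $w=(h,m)\in\mathbf Z^2$, write $F(w)=F(h/m)$, where $h/m\in\mathbf P^1(\mathbf F_p)$. Set $F(w)=0$ if $w\in p\mathbf Z^2$. Since $2M<p$, Poisson summation in $n$ gives
$$S=\sum_{w\in\mathbf Z^2}\Phi(w)F(w),\qquad \Phi(h,m)=p^{-1/2}\int f(m,y)e(-hy/p)\,dy.$$
Here $\Phi$ is a Schwartz function on $\mathbf R^2$. It vanishes unless $m\in[M/2,2M]$, and $\Phi\ll Np^{-1/2}$. Plancherel's formula in $h$ gives
$$\big\|(\tfrac HZ\partial_h)^i(\tfrac MZ\partial_m)^j\Phi\big\|_2^2\ll_{i,j}MN.\tag{7}$$

Give $\mathbf R^2$ the Euclidean norm $\|w\|^2=(h/H)^2+(m/M)^2$. Integration by parts shows that $\Phi\ll_A N(1+p^\varepsilon|h|/H)^{-A}$ for every $A$. So the sum of $|\Phi(w)|$ over integer vectors with $\|w\|>3$ is $O(p^{-10})$, and we may drop such vectors freely.

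**Step 2: factoring the vector.** Let $\ell$ be a prime in $[L,2L]$. There are $\ell+1$ sublattices of index $\ell$ in $\mathbf Z^2$. A vector in $\ell\mathbf Z^2$ lies in all of them, and every other vector lies in exactly one.

For each of these lattices, fix one positively oriented, Lagrange-reduced basis $w_1,w_2$ for our norm. Thus $\|w_1\|\le\|w_2\|$, and the angle between the two vectors lies in $[\pi/3,2\pi/3]$. Let $\gamma$ be the matrix with columns $w_1,w_2$. From now on $\gamma$ runs only over these chosen matrices. We have
$$S=\sum_{\det\gamma=\ell}\ \sum_{v\in\mathbf Z^2}\Phi(\gamma v)F(\gamma v)-\ell\sum_{w\in\ell\mathbf Z^2}\Phi(w)F(w).\tag{8}$$

The last term is $\ll\ell\cdot(HM/\ell^2)\cdot Np^{-1/2}\le Z(MN)^{1/2}p^{1/4}$. A line through the origin contains $O(M)$ integer points of the support of $\Phi$. So the terms with $v_1v_2=0$ contribute $\ll LM\cdot Np^{-1/2}=MNp^{-1/4}$. Both errors are $O(ZMN\,E(MN))$.

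We now average (8) over the $\gg L/\log p$ primes $\ell\in[L,2L]$. This involves $O(L^2)$ matrices. Since the bases are reduced,
$$\|w_1\|\|w_2\|\asymp 1/R,\qquad\|\gamma v\|\gg|v_1|\|w_1\|+|v_2|\|w_2\|.$$
As $1/p\le\|w_1\|\ll1$, we can sort the matrices dyadically into $O(\log p)$ classes $\Gamma$. In each class $\|w_i\|\asymp1/R_i$, for some $R_1,R_2>0$ with $R_1R_2=R$. Thus every $\gamma\in\Gamma$ satisfies
$$\gamma=\begin{pmatrix}h_1&h_2\\m_1&m_2\end{pmatrix},\qquad h_i\ll H/R_i,\quad m_i\ll M/R_i,\tag{9}$$
and $\|\gamma v\|\le3$ forces $|v_i|\le CR_i$ for an absolute constant $C$. Put
$$\mathcal V=\{v\in\mathbf Z^2:0<|v_i|\le CR_i\text{ for }i=1,2\},\qquad T=\sum_{v\in\mathcal V}\sum_{\gamma\in\Gamma}\Phi(\gamma v)F(\gamma v).$$
Since $\varepsilon$ is arbitrary, it suffices to prove, for each class, that
$$T/L\ll p^\varepsilon ZMN\,E(MN).\tag{10}$$

**Step 3: Cauchy–Schwarz.** For $v,v'\in\mathcal V$ we have $0<|v_1v_2'|<p/2$, by (6). So $v_1/v_2\equiv v_1'/v_2'\pmod p$ holds only if $v_1v_2'=v_1'v_2$. For $x\in\mathbf P^1(\mathbf F_p)$, let $\nu(x)$ count the $v\in\mathcal V$ with $v_1/v_2\equiv x$. There are $O(R)$ choices of $(v_1,v_2')$, so the divisor bound gives $\sum_x\nu(x)^2\ll p^\varepsilon R$.

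For $t\in\mathbf R^2$, put $\Psi_x(t)=\sum_{\gamma\in\Gamma}F(\gamma x)\Phi(\gamma t)$. The inner sum in $T$ is $\Psi_x(v)$ with $x=v_1/v_2$. Hence
$$|T|^2\le\Big(\sum_x\nu(x)\|\Psi_x\|_\infty\Big)^2\ll p^\varepsilon R\sum_x\|\Psi_x\|_\infty^2.$$
Apply the inequality $\|\phi\|_\infty^2\le\int_{\mathbf R}(|\phi|^2+|\phi'|^2)$, rescaled, in each variable. With $D_i=(R_i/Z)\,\partial/\partial t_i$, it gives
$$\|\Psi_x\|_\infty^2\le\frac{Z^2}R\sum_{D\in\{1,D_1,D_2,D_1D_2\}}\|D\Psi_x\|_2^2.$$
Expanding the square,
$$\sum_x\|D\Psi_x\|_2^2=\sum_{\gamma,\gamma'\in\Gamma}\big\langle D(\Phi\circ\gamma),D(\Phi\circ\gamma')\big\rangle\sum_xF(\gamma x)\overline{F(\gamma'x)}.$$
The chain rule, (7), (9) and $\det\gamma\ge L$ give $\|D(\Phi\circ\gamma)\|_2^2\ll MN/L$. So each inner product is $O(MN/L)$.

Call $(\gamma,\gamma')$ *bad* if $\gamma\gamma'^{-1}\bmod p$ lies in $G$, and let $\mathcal B$ be the number of bad pairs. The last sum over $x$ is $O(p)$ for bad pairs, and $O(\sqrt p)$ for the others by (4). Therefore
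$$|T|^2\ll p^\varepsilon Z^2\,\frac{MN}L\,\big(L^4\sqrt p+\mathcal Bp\big).\tag{11}$$

**Step 4: counting bad pairs.** Let $(\gamma,\gamma')$ be bad, with determinants $\ell,\ell'$. The integer matrix $g=\gamma\,\mathrm{adj}(\gamma')=\ell'\gamma\gamma'^{-1}$ has determinant $\ell\ell'$, and its reduction lies in $G$. By (9),
$$g=\begin{pmatrix}h_1m_2'-h_2m_1'&h_2h_1'-h_1h_2'\\ m_1m_2'-m_2m_1'&m_2h_1'-m_1h_2'\end{pmatrix}=\begin{pmatrix}O(L)&O(LH/M)\\O(LM/H)&O(L)\end{pmatrix}.$$
The top entries are $O(p)$, by (6). So by Lemma 2, the bottom row determines $g$ up to $O(1)$ choices. The same holds for $g/\ell$ when this matrix is integral.

* *Suppose $g\not\equiv0\pmod\ell$.* Counting bottom rows, there are $O(L^2(1+M/H))$ possible $g$. Each allows at most two values of $\ell$. We have
$$\ell\mathbf Z^2\subsetneq g\mathbf Z^2+\ell\mathbf Z^2\subseteq\gamma\mathbf Z^2.$$
Since $\ell\mathbf Z^2$ has prime index in $\gamma\mathbf Z^2$, the second inclusion is an equality. We chose one matrix for each lattice, so $g$ and $\ell$ determine $\gamma$, and then $\gamma'$.

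* *Suppose $g\equiv0\pmod\ell$.* Then $\ell=\ell'$ and $\gamma=(g/\ell)\gamma'$. Counting bottom rows, there are $O(1+M/H)$ possible $g/\ell$. There are $O(L^2)$ possible $\gamma'$.

Hence $\mathcal B\ll L^2(1+M/H)\le L^2(1+MN/p)$. As $L=p^{1/4}$, (11) becomes
$$|T/L|^2\ll p^\varepsilon Z^2MN\,p^{3/4}(1+MN/p)=p^\varepsilon\big(ZMN\,E(MN)\big)^2.$$
This proves (10). ∎

## 5. Proof of Theorem 1

We write $E=E(X)$ and use the inequalities
$$E\ge p^{-1/8},\qquad E\ge p^{3/8}X^{-1/2}.\tag{12}$$
To prove (1), we may assume $QE<1$, so that $X>p^{3/4}$. Write $\mathcal S(a)=\sum_na(n)K(n)V(n/X)$. It suffices to show that
$$\mathcal S(\Lambda)\ll p^{O(\varepsilon)}X(QE)^{1/2},\tag{13}$$
where $\Lambda$ is the von Mangoldt function and the constant in $O(\varepsilon)$ is absolute. Indeed, we can apply (13) to $V(t)/\log(Xt)$, and proper prime powers contribute $O(X^{1/2})=O(XE)$.

### Very large $X$

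Suppose $\log X>p^\varepsilon$. For $p\nmid a$, the prime number theorem in progressions [MV, Corollary 11.17] states that
$$\sum_{\substack{n\le y\\ n\equiv a\ (p)}}\Lambda(n)=\frac{y-\chi(a)y^{\sigma}/\sigma}{p-1}+O\big(ye^{-c_0\sqrt{\log y}}\big).$$
Here $c_0>0$ is absolute, and the term with $\chi$ occurs only if the quadratic character $\chi$ has an exceptional zero $\sigma\in(1/2,1)$. By (3), we get $\sum_{n\le y}\Lambda(n)K(n)\ll Xp^{-1/2}$ for $X/2\le y\le2X$. Partial summation gives $\mathcal S(\Lambda)\ll QXp^{-1/2}\le XQE$, which implies (13).

From now on $\log X\le p^\varepsilon$, so powers of $\log X$ are absorbed in $p^{O(\varepsilon)}$.

### The identity

Put $U=1/(QE)$, so that $1<U\le p^{1/8}$. Let $\mu_U$ and $\Lambda_U$ be the restrictions of $\mu$ and $\Lambda$ to $[1,U]$, and let $\delta$ be the unit for Dirichlet convolution. The functions
$$\Lambda^\sharp=\Lambda-\Lambda_U,\qquad\rho=\delta-\mu_U*1$$
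vanish on $[1,U]$, and $\mathcal S(\Lambda)=\mathcal S(\Lambda^\sharp)$. Expanding $\rho*\rho$ and using $\Lambda*1=\log$, we obtain
$$\Lambda^\sharp=\Lambda^\sharp*\rho*\rho+(\log-\Lambda_U*1)*(2\mu_U-\mu_U*\mu_U*1).\tag{14}$$
The last product is a sum of four terms $a*s_1*s_2$. In each, $s_1\in\{\delta,1\}$, $s_2\in\{1,\log\}$, and $a(r)$ is supported on $r\le U^3$. All coefficients that occur below are $\ll\tau(n)^{O(1)}\log X$, where $\tau$ is the divisor function. Their mean squares are therefore $\ll(\log X)^{O(1)}$.

### The bilinear terms

Suppose $U\le M\le\max((2X)^{1/3},U^3)$. Then $1/M\le QE$ and $p^{-1/2}\le E$. Also $M\sqrt p/X\ll E$, because (12) gives
$$\sqrt p\,X^{-2/3}\le E^{4/3}\le E,\qquad \frac{U^3\sqrt p}X\le E^{-3}\cdot p^{-1/4}E^2\le E.$$
So for such $M$ and such coefficients, Lemma 3 gives the bound $p^{O(\varepsilon)}X(QE)^{1/2}$.

In $\mathcal S(\Lambda^\sharp*\rho*\rho)$, all three variables exceed $U$. Split each into ranges $(2^jU,2^{j+1}U]$. In every nonzero piece, the lowest of the three ranges is $(M,2M]$ with $U\le M\le(2X)^{1/3}$. Merging the other two variables, we can apply the bound above.

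After a dyadic splitting of $r$, the same bound handles the part of $\mathcal S(a*s_1*s_2)$ with $U<r\le U^3$.

### The smooth terms

It remains to bound
$$\sum_{r\le U}a(r)\sum_{m,n}s_1(m)s_2(n)K(rmn)V(rmn/X).\tag{15}$$
Fix a smooth $\omega$, supported in $[1/2,2]$, with $\sum_{j\ge0}\omega(t/2^j)=1$ for $t\ge1$. Note that $\omega(m)=\delta(m)$ for positive integers $m$. This partition splits the inner sum into $O(\log X)$ sums with $MN\asymp X/r$. After division by $\log X$, their weights satisfy the hypotheses of Proposition 4.

Since $r<p$, the function $n\mapsto K(rn)$ is the trace function of a geometrically irreducible, non-exceptional sheaf with the same conductor. Also $E(X/r)\le r^{1/2}E$. By Proposition 4, (15) is
$$\ll p^{O(\varepsilon)}\sum_{r\le U}Q\,\frac Xr\,r^{1/2}E\ll p^{O(\varepsilon)}XQE\,U^{1/2}=p^{O(\varepsilon)}X(QE)^{1/2}.$$
This proves (13), and hence (1).

### The sharp cutoff

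To prove (2), we may assume $E<1$. Put $Q=E^{-1/3}$. Choose $V$ with parameter $Q$, supported in $[1/2,1]$, with $0\le V\le1$ and $V(t)=1$ for $1/2+1/Q\le t\le1-1/Q$. For each $Y=X/2^j\ge2$, (1) gives
$$\sum_{Y/2<q\le Y}K(q)\ll Y/Q+1+p^\varepsilon Y(QE(Y))^{1/2}.$$
Since $YE(Y)^{1/2}\le(Y/X)^{3/4}XE^{1/2}$, summing over $j$ gives
$$\sum_{q\le X}K(q)\ll X/Q+\log X+p^\varepsilon X(QE)^{1/2}\ll p^\varepsilon XE^{1/3}.$$

The conductor entered only through (D), (F) and the reduction in §2, and each time polynomially. This completes the proof of Theorem 1. ∎
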